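# Invariant directions of singular measures, and residual finite-dimensionality of $C^*(\mathbb Z^2\rtimes SL_2(\mathbb Z))$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb Z^2\rtimes SL_2(\mathbb Z)$ has property FD, so its full C\*-algebra is residually finite-dimensional. This answers a question of Shulman and Skalski. It also shows that property FD is compatible with property (T) relative to an infinite subgroup. The proof rests on a general theorem: every nonatomic singular measure on a manifold of dimension at least two carries a field of probability measures on proper tangent subspaces that is invariant under all $C^1$ symmetries of the measure class. As further applications we exhibit a successor of $E_0$ under measure reducibility, and we classify the stationary measures of symmetric uniformly expanding volume-preserving $C^1$ random walks in all dimensions.

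## 1. Introduction

### Residual finite-dimensionality

A C\*-algebra is *residually finite-dimensional* (RFD) if its finite-dimensional representations separate points. A group $G$ has *property FD* [LS] if its representations with finite image separate the points of the full C\*-algebra $C^*(G)$.

Shulman and Skalski [SS] characterized the RFD crossed products of amenable actions. For $C(X)\rtimes G$ the conditions are that $G$ is maximally almost periodic and that periodic points are dense. In [SS, §3.6] they ask whether, for commutative coefficients, amenability can be replaced by the assumption that $C^*(G)$ is RFD. They single out a test case: is $C^*(\mathbb Z^2\rtimes SL_2(\mathbb Z))$ RFD? The best previous result I know is that this algebra is MF [Sh].

Property FD is known for free and surface groups [LS], and for 3-manifold groups, limit groups and related classes (see [FW]). Many higher-rank arithmetic groups are not RFD [Be]. Extending [LS, Question 6.5], Fournier-Facio and Willett [FW] ask whether FD or RFD can hold for an infinite Kazhdan group, or even for a group with property (T) relative to an infinite subgroup.

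**Theorem A.** *The group $\mathbb Z^2\rtimes GL_2(\mathbb Z)$ and all its subgroups have property FD. In particular, $C^*(\mathbb Z^2\rtimes SL_2(\mathbb Z))$ is RFD.*

Since $\mathbb Z^2\rtimes SL_2(\mathbb Z)$ has property (T) relative to $\mathbb Z^2$, this also answers the relative form of the question in [FW]. I do not settle the question for Kazhdan groups. The general question of [SS] has a negative answer (Proposition 8.1), so Theorem A needs more than density of periodic points. It comes from a rigidity theorem for quasi-invariant measures.

**Theorem B.** *Let $\Gamma\le SL_2(\mathbb Z)$, and let $\mu$ be a Borel probability measure on $\mathbb T^2$ that is singular to Haar measure.*

*(a) If $\mu$ is $\Gamma$-quasi-invariant and gives no mass to torsion points, then the action is amenable. That is, there are Borel maps $\zeta^n:\mathbb T^2\to\operatorname{Prob}(\Gamma)$ with $\|\zeta^n_{gx}-g\zeta^n_x\|_1\to0$ for all $g\in\Gamma$ and $\mu$-a.e. $x$.*

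*(b) In all cases, the orbit equivalence relation is hyperfinite on a $\mu$-conull Borel set.*

For *invariant* measures, (a) says that a nonamenable $\Gamma$ preserves only mixtures of Haar measure and measures on finite orbits. That case is due to Bourgain–Furman–Lindenstrauss–Mozes [BFLM] and Benoist–Quint [BQ]. Part (b) implies that the orbit relation of $SL_2(\mathbb Z)$ on $\mathbb T^2$ is a successor of $E_0$ under measure reducibility (Corollary 7.1). Conley and Miller [CM] left open whether any such successor exists.

### The main theorem

Write $\operatorname{Gr}(V)$ for the compact space of nonzero proper subspaces of a real vector space $V$.

**Theorem C.** *Let $M$ be a smooth manifold of dimension $d\ge2$. Let $\mu$ be a finite Borel measure on $M$ that has no atoms and is singular to volume. There is a measurable field of probability measures $\nu_x$ on $\operatorname{Gr}(T_xM)$ with the following property. If $f$ is a $C^1$ diffeomorphism between open subsets of $M$, and $K$ is a Borel subset of its domain with $f_*(\mu|_K)\ll\mu$, then*
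$$\nu_{f(x)}=Df(x)_*\nu_x\qquad\text{for $\mu$-a.e. }x\in K .$$

For example, suppose a group of $C^1$ diffeomorphisms preserves no probability measure on the bundle $\operatorname{Gr}(TM)$. Then each of its ergodic invariant probability measures on $M$ is finitely supported or absolutely continuous. A precursor of Theorem C, for planar self-affine measures of dimension less than two, is due to Hochman and Rapaport [HR].

### Random walks

Let $p$ be a finitely supported probability measure on the volume-preserving $C^1$ diffeomorphisms of a closed Riemannian manifold $M$ of dimension $d\geq 2$. Call $p$ *uniformly expanding* if for each $0<k<d$ there is $N$ such that
$$\int\log\operatorname{Jac}(Df|_V)\,dp^{*N}(f)>0\qquad\text{for every tangent $k$-plane }V.$$
Let $\check p$ be the image of $p$ under inversion.

**Theorem D.** *Suppose $p$ is uniformly expanding.*

*(a) Every $p$-stationary probability measure is invariant.*

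*(b) Suppose $\check p$ is also uniformly expanding, for instance because $p$ is symmetric. Then every ergodic stationary measure is either uniform on a finite orbit or the normalized restriction of volume to an invariant set.*

Brown and Rodriguez Hertz [BRH] treated $C^2$ surface diffeomorphisms. Brown, Eskin, Filip and Rodriguez Hertz [BEFR1] proved (a) for $C^\infty$ maps. They obtained the dichotomy in (b) for $C^\infty$ maps and measures with no zero Lyapunov exponent, a condition that always fails for symmetric walks in odd dimension. Zero exponents are allowed in [BZ, BEFR2] under further hypotheses on the walk. Theorem D needs only $C^1$ regularity and no further condition on exponents. It does not contain those results: part (b) assumes something about $\check p$, and it does not assert that volume is ergodic.

### Method

We blow up $\mu$ at a typical point and average over scales, as in Hochman's theory of tangent distributions [Ho]. Gaussian entropy then defines a function on the symmetric space of ellipsoids. The key observation is that this function is *geodesically convex*, and that its second derivative is the mean square of a commutator.

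A convex function either singles out subspaces or is constant in many directions. (Adams and Ballmann [AB] use convex functions in a similar spirit.) In the second case the commutator vanishes, which forces the blow-ups to be point masses or Lebesgue measure. We handle point masses with slowly varying weights, in the manner of Patterson [Pa]. We handle Lebesgue blow-ups with the H-measures of Tartar [Ta] and Gérard [Gé].

## 2. Blow-ups

In Sections 2–6, $\mu$ is a compactly supported probability measure on $\mathbb R^d$ with $d\ge2$, and $\operatorname{Gr}=\operatorname{Gr}(\mathbb R^d)$. This is no loss for Theorem C. Partition $M$ into countably many Borel sets, each inside a chart, and transport $\mu$ by charts with disjoint images in the unit ball.

A *piece* is a pair $(f,K)$ as in Theorem C, with $K$ compact and $\mu(K)>0$. By inner regularity, compact sets suffice. A measurable field $x\mapsto\nu_x$ with values in a $GL_d(\mathbb R)$-space is *invariant* if $\nu_{f(x)}=Df(x)\nu_x$ a.e. on $K$ for every piece. A set is invariant if its indicator is.

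### Limits of fields

Let $Y$ be a Polish space with a continuous action of $GL_d(\mathbb R)$. Say that fields $\nu^n$ of probability measures on $Y$ *converge* to $\nu$ if
$$\int\delta_x\otimes\nu^n_x\,d\mu\longrightarrow\int\delta_x\otimes\nu_x\,d\mu\quad\text{weakly}.$$
A subsequence converges whenever the measures $\int\nu_x^n\,d\mu$ are tight.

Continuous functions are dense in $L^1(\mu)$. So for every bounded continuous $\Phi$, convergence of the fields implies that $x\mapsto\int\Phi(x,\cdot)\,d\nu^n_x$ converges weak\* in $L^\infty(\mu)$. Together with $f_*(\mu|_K)\ll\mu$, this gives:

**(L)** For every piece and every bounded continuous $\Psi$ on $Y$, the *defects*
$$x\mapsto \nu^n_{f(x)}(\Psi)-\nu^n_x(\Psi\circ Df(x))$$
converge weak\* in $L^\infty(K,\mu)$ to the defect of $\nu$.

### The space of blow-ups

Put $\omega(w)=(1+|w|^2)^{-d}$. Let $\mathcal M$ be the set of nonzero Radon measures $m$ on $\mathbb R^d$ with $\int\omega\,dm<\infty$, modulo positive scalars. Identify $m$ with the probability measure $\omega m/\int\omega\,dm$, and use the bounded Lipschitz metric $\varrho$. Then $\mathcal M$ is Polish and contains Lebesgue measure, denoted $\mathrm{Leb}$. The affine group acts continuously on $\mathcal M$, because $\omega(gw)/\omega(w)$ is bounded above and below, locally uniformly in $g$.

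Let $\mu_{x,r}\in\mathcal M$ be the image of $\mu$ under $y\mapsto(y-x)/r$. Put
$$Z_r(x)=Z_r^\mu(x)=\int\omega\Big(\frac{y-x}{r}\Big)d\mu(y)\ \ge\ 2^{-d}\mu(B(x,r)).$$

For any probability measures $\mu,\mu'$ and any $R\geq1$,
$$\int\frac{\mu(B(x,Rr))}{\mu'(B(x,r))}\,d\mu'(x)\le CR^d .$$
To see this, apply Fubini and cover each ball of radius $Rr$ by $CR^d$ sets of diameter less than $r$. Each such set contributes at most $1$. Summing over dyadic $R$ gives, for all $R\ge0$,
$$\int\frac1{\mu'(B(x,r))}\int_{|y-x|\ge Rr}\omega\Big(\frac{y-x}r\Big)d\mu(y)\,d\mu'(x)\le C(1+R)^{-d}. \tag{2.1}$$
Here $C$ depends only on $d$. Taking $\mu'=\mu$ shows that the laws of $\mu_{x,r}$, for $x\sim\mu$, are tight in $\mathcal M$ uniformly in $r$.

For $\rho\in L^1(\mu)$ and $\mu$-a.e. $x$, as $r\to0$,
$$r^{2d}=o(Z_r(x)),\qquad \int|\rho(y)-\rho(x)|\,\omega\Big(\frac{y-x}r\Big)d\mu(y)=o(Z_r(x)). \tag{2.2}$$
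The first statement holds because $\liminf r^{-d}\mu(B(x,r))>0$ a.e. For the second, write the weight as a mixture of indicators of balls centred at $x$. Radii above any fixed bound have total weight $O(r^{2d})$. Besicovitch's differentiation theorem handles the small radii.

**Lemma 2.1.** *As $r\to0$:*

*(a) If $0\ne\lambda\ll\mu$ is finite, then for $\lambda$-a.e. $x$ the total variation distance between $\lambda_{x,r}$ and $\mu_{x,r}$ tends to $0$.*

*(b) For every piece, $\varrho(\mu_{f(x),r},Df(x)\mu_{x,r})\to0$ in measure on $K$.*

*Proof.* Part (a) follows from (2.2).

For (b), let $\lambda=\mu|_K$. By (a), applied at $x$ and at $f(x)$, it suffices to compare $Df(x)\lambda_{x,r}$ with $(f_*\lambda)_{f(x),r}$. The latter is the image of $\lambda_{x,r}$ under
$$f_{x,r}(w)=\frac{f(x+rw)-f(x)}r .$$
These maps converge locally uniformly to $Df(x)$. Since $f$ is bi-Lipschitz on $K$, we have $|f_{x,r}(w)|\asymp|w|$ on the support of $\lambda_{x,r}$. So the distance tends to $0$ uniformly while $\lambda_{x,r}$ stays in a compact subset of $\mathcal M$. Tightness finishes the proof. ∎

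Let $\tau_n$ be the law of $e^{-t}$, with $t$ uniform in $[0,t_n]$. Choose $t_n\to\infty$ so that the fields $\int\delta_{\mu_{x,r}}\,d\tau_n(r)$ converge. Call the limit $P_x\in\operatorname{Prob}(\mathcal M)$.

The field $P_x$ is invariant, by Lemma 2.1(b) and (L). The averaging in $t$ makes almost every $P_x$ invariant under dilations.

## 3. Entropy is geodesically convex

Let $\mathcal P$ be the cone of positive definite matrices, with the action $g\cdot Q=g^{-t}Qg^{-1}$. For a symmetric matrix $B$, write $B(w)=w^tBw$, and let $\partial_B$ be the derivative in $Q$ in the direction $B$.

The next identities are standard for Gaussian channels [GSV, PP]. We include the computation.

**Lemma 3.1.** *Let $X$ have a compactly supported law $\lambda$, and let $Y=X+y$ with $y\sim N(0,Q^{-1})$ independent of $X$. Put*
$$\Sigma=\operatorname{Cov}(X\mid Y),\qquad J(Q)=-\mathbb E\log\int e^{-Q(w-Y)/2}d\lambda(w).$$
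*Then*
$$\partial_BJ=\tfrac12\mathbb E\operatorname{tr}(B\Sigma),\qquad \partial_B\,\mathbb E\Sigma=-\mathbb E[\Sigma B\Sigma]. \tag{3.1}$$

*Proof.* Let $h=QY$ and $\psi(Q,h)=\log\int e^{h\cdot w-Q(w)/2}d\lambda(w)$. With gradients taken in $h$, we have $a:=\nabla\psi=\mathbb E[X\mid Y]$ and $\nabla^2\psi=\Sigma$. The density of $h$ is $e^\psi\gamma_Q$, where $\gamma_Q$ is the density of $N(0,Q)$.

Put $\Delta_B=\sum B_{ij}\partial_{h_i}\partial_{h_j}$. Then $\partial_B\gamma_Q=\frac12\Delta_B\gamma_Q$ and $\partial_Be^\psi=-\frac12\Delta_Be^\psi$. Let $u(Q,h)$ be smooth, with derivatives of polynomial growth in $h$. Integration by parts gives $\partial_B\mathbb Eu=\mathbb E\mathcal L_Bu$, where
$$\mathcal L_Bu=\partial_Bu+\tfrac12\Delta_Bu+Ba\cdot\nabla u .$$
The equation for $e^\psi$ yields
$$\mathcal L_B\psi=\tfrac12B(a),\qquad\mathcal L_Ba=0,\qquad\mathcal L_B(aa^t)=\Sigma B\Sigma.$$
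Now use $J=\frac d2+\frac12\mathbb EQ(X)-\mathbb E\psi$ and $\mathbb E\Sigma=\mathbb E[XX^t]-\mathbb E[aa^t]$. ∎

For $m\in\mathcal M$, put
$$U(m,Q,y)=\frac{\int e^{-Q(w-y)/2}\,dm(w)}{\int\omega\,dm}.$$
Let $\Sigma(m,Q,y)$ be the covariance of the probability measure proportional to $e^{-Q(w-y)/2}dm(w)$. Both $U$ and $\Sigma$ are jointly continuous. Let $\mathbb E_{x,Q}$ denote expectation over independent $m\sim P_x$ and $y\sim N(0,Q^{-1})$. Define
$$I_x(Q)=-\mathbb E_{x,Q}\log U .$$

**Lemma 3.2.** *For a.e. $x$, the function $I_x$ is $C^2$ and satisfies (3.1), with $I_x$ in place of $J$ and $\mathbb E_{x,Q}$ in place of $\mathbb E$. Moreover, $|I_x(1)|$ is bounded by a constant depending only on $d$.*

*Proof.* Let $\lambda$ be the normalized restriction of $\mu$ to a set $A$ of positive measure. Take $x\sim\lambda$, $m=\lambda_{x,r}$ and $y\sim N(0,Q^{-1})$. This is the situation of Lemma 3.1 with $X=x/r$, and $-\mathbb E\log U$ differs from $J$ by a constant independent of $Q$.

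Conditional Jensen gives $\mathbb E(\operatorname{tr}\Sigma)^4\le\mathbb E|y|^8$. Also,
$$e^{-C_Q(1+|y|^2)}\,\frac{\lambda(B(x,r))}{Z^\lambda_r(x)}\le U\le C_Q(1+|y|^2)^d .$$
By (2.1), we obtain
$$\mathbb E\big[\|\Sigma\|^4+|\log U|^2\big]\le C'(Q), \tag{3.2}$$
where $C'$ is continuous and independent of $\lambda$ and $r$.

Integrate (3.1) along a straight segment in $\mathcal P$, average over $\tau_n$, and let $n\to\infty$. By Lemma 2.1(a), the law of $m$ converges to $\mu(A)^{-1}\int_AP_x\,d\mu$. By (3.2), the integrands are uniformly integrable. So (3.2) and the integrated identities hold for the limit law.

Since $A$ is arbitrary, they hold for almost every $P_x$, for all rational $Q$ and all segments with rational endpoints. Write $y=Q^{-1/2}z$ with $z$ standard Gaussian. Fatou's lemma extends (3.2) to all $Q$. Uniform integrability then makes all the expectations continuous in $Q$, and the lemma follows. ∎

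Put
$$c(g,m)=\log\frac{\int\omega(gw)\,dm(w)}{\int\omega\,dm}.$$
Since $U(gm,g\cdot Q,gy)=e^{-c(g,m)}U(m,Q,y)$, on every piece we have
$$I_{f(x)}(Df(x)\cdot Q)=I_x(Q)+\int c(Df(x),m)\,dP_x(m). \tag{3.3}$$

The same computation with dilation invariance shows that $I_x(sQ)-I_x(Q)$ does not depend on $Q$. Differentiating in $s$ and in $Q$, and using (3.1), gives $\mathbb E_{x,Q}\Sigma=\mathbb E_{x,Q}[\Sigma Q\Sigma]$. With $S=Q^{1/2}\Sigma Q^{1/2}$, this reads
$$\mathbb E_{x,Q}S=\mathbb E_{x,Q}S^2. \tag{3.4}$$
Since $\mathbb ES^2\ge(\mathbb ES)^2$, it follows that $0\le\mathbb ES\le1$.

The geodesics of $\mathcal P$ through $Q$ are $Q_t=Q^{1/2}e^{tA}Q^{1/2}$ with $A$ symmetric. The first derivative of $I_x(Q_t)$ at $t=0$ is $\frac12\mathbb E\operatorname{tr}(AS)$. So $I_x$ is Lipschitz, with a constant depending only on $d$. By (3.1) and (3.4),
$$\frac{d^2}{dt^2}\Big|_{t=0}I_x(Q_t)=\tfrac12\,\mathbb E_{x,Q}\operatorname{tr}(A^2S-ASAS)=\tfrac14\,\mathbb E_{x,Q}\|AS-SA\|_{\rm HS}^2 . \tag{3.5}$$

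Let $\mathcal X=\mathcal P/\mathbb R_{>0}\cong\{Q:\det Q=1\}$. This is a symmetric space of nonpositive curvature, with base point $o=1$. Let $F_x$ be the restriction of $I_x$ to $\{\det Q=1\}$. We have proved:

**Proposition 3.3.** *For a.e. $x$, the function $F_x$ on $\mathcal X$ is convex, Lipschitz and $C^2$. Modulo additive constants, $x\mapsto F_x$ is an invariant field.*

## 4. The dichotomy

If $F_x$ attains its minimum, let $\mathcal J_x$ be the space of operators on $\mathbb R^d$ that are self-adjoint for every minimizing inner product $Q$. Call $x$ *irreducible* if $F_x$ attains its minimum and $\mathcal J_x$ consists of scalars.

The set $\{(x,Q):\nabla F_x(Q)=0\}$ is measurable and has closed sections. So these objects are measurable, by the measurable selection theorem. They are invariant by Proposition 3.3.

**Lemma 4.1.** *On the set of points that are not irreducible, there is an invariant field of probability measures on $\operatorname{Gr}$.*

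*Proof.* Suppose first that $F_x$ has a minimum and $\mathcal J_x$ contains a nonscalar operator. The form $\operatorname{tr}T^2$ is positive definite on $\mathcal J_x$ and is invariant under conjugation. It therefore defines a canonical Gaussian random element $T\in\mathcal J_x$, which is almost surely nonscalar. Let $\nu_x$ be the law of the top eigenspace of $T$.

Suppose now that $F_x$ has no minimum. Let $\Phi^x_t$ be the flow of $-\nabla F_x$, which depends measurably on $x$. By convexity this flow does not increase distances, and
$$\frac d{dt}\,\tfrac12\operatorname{dist}(\Phi^x_to,Q)^2\le F_x(Q)-F_x(\Phi^x_to)\qquad(Q\in\mathcal X).$$
Thus $F_x(\Phi^x_to)\to\inf F_x$, and so $Q_n(x):=\Phi_n^xo$ leaves every compact set. On a piece,
$$\operatorname{dist}\big(Q_n(f(x)),Df(x)\cdot Q_n(x)\big)\le\operatorname{dist}(o,Df(x)\cdot o). \tag{4.1}$$

Let $Q\ne o$ have eigenvalues $a_1\le\dots\le a_d$, and let $E_k(Q)$ be the span of its first $k$ eigenvectors. Put
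$$\nu(Q)=\sum_{k:\,a_k<a_{k+1}}\frac{\log(a_{k+1}/a_k)}{\log(a_d/a_1)}\,\delta_{E_k(Q)} .$$

Write $g=Df(x)$, $Q=Q_n(x)$ and $Q'=Q_n(f(x))$. By (4.1), $Q'(gw)\asymp Q(w)$ uniformly in $n$ and $w$. By the minimax principle, corresponding eigenvalues of $Q$ and $Q'$ are comparable. For a unit vector $w\in E_k(Q)$ we have $Q'(gw)=O(a_k)$, so
$$\operatorname{dist}(gw,E_k(Q'))^2=O(a_k/a_{k+1}).$$
Since $a_d/a_1\to\infty$, it follows that $\nu(Q')-g_*\nu(Q)\to0$ weakly. By (L), any subsequential limit of the fields $\nu(Q_n(x))$ is invariant. ∎

**Lemma 4.2.** *For a.e. irreducible $x$, the measure $P_x$ is concentrated on the two points $\delta_0$ and $\mathrm{Leb}$.*

*Proof.* Use linear coordinates in which the identity is a minimizer. If $e^A$ is another minimizer, then $F_x(e^{tA})$ is constant for $0\le t\le1$. By (3.5), $\Sigma$ commutes with $A$ almost surely. Finitely many such $A$ span all the others. So almost surely $\Sigma\in\mathcal J_x$, and $\Sigma$ is scalar.

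The variable $y$ has full support and is independent of $m$. Hence for $P_x$-a.e. $m$, the function
$$\psi(y)=\log\int e^{y\cdot w-|w|^2/2}dm(w)$$
has scalar Hessian $\sigma(y)\cdot 1$ at every $y$. For $i\ne j$,
$$\partial_j\sigma=\partial_j\partial_i^2\psi=\partial_i(\partial_i\partial_j\psi)=0 .$$
As $d\ge2$, the function $\sigma$ is constant and $\psi$ is quadratic.

By uniqueness of Laplace transforms, either $m=\delta_a$, or $m=e^{q(w)}dw$ for a polynomial $q$ of degree at most two with $q(0)=0$. Both families are invariant under dilations. The laws of $a$ and $q$ are therefore finite dilation-invariant measures, so they are concentrated at $0$. ∎

## 5. When the blow-ups are point masses

**Lemma 5.1.** *Suppose $\mu$ has no atoms and $P_x(\{\delta_0\})=1$ a.e. Then there is an invariant field of probability measures on lines.*

*Proof.* We have $-\frac d{dt}\log Z_{e^{-t}}(x)=\Psi(\mu_{x,e^{-t}})$, where
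$$\Psi(m)=\int\frac{2d|w|^2}{1+|w|^2}\,\omega\,dm\Big/\int\omega\,dm .$$
The function $\Psi$ is bounded and continuous, and vanishes at $\delta_0$. Hence
$$-\frac1{t_n}\int\log Z_{e^{-t_n}}\,d\mu\to0 .$$

Fix $0<\varepsilon<1$. If $\int|y-x|^{-\varepsilon}d\mu(y)$ is finite, then $Z_r(x)=O(r^\varepsilon)$. Since $Z_r\le1$, Fatou's lemma now gives
$$\int|y-x|^{-\varepsilon}d\mu(y)=\infty\qquad\text{for a.e. }x. \tag{5.1}$$

Put $k_r(v)=\max(|v|,r)^{-\varepsilon}$. Let $\eta_x^r$ be the probability measure proportional to $k_r(y-x)d\mu(y)$. Let $\nu^{r}_x$ be its image under $y\mapsto\mathbb R(y-x)$, which is defined because $\mu(\{x\})=0$.

By (5.1), $\eta^r_x$ concentrates near $x$ as $r\to0$. The weight $k_r$ is a mixture of indicators of balls. So, as in (2.2), replacing $\mu$ by $\lambda\ll\mu$ changes $\eta_x^r$ by $o(1)$ in total variation for $\lambda$-a.e. $x$. Given a piece, we may therefore compute $\eta^r_x$ from $\mu|_K$, and $\eta^r_{f(x)}$ from $f_*(\mu|_K)$.

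Choose $L$ larger than $\|Df\|$ and $\|Df^{-1}\|$ on $K$. For $y$ near $x$,
$$L^{-\varepsilon}\le \frac{k_r(f(y)-f(x))}{k_r(y-x)}\le L^\varepsilon .$$
The angle between $f(y)-f(x)$ and $Df(x)(y-x)$ tends to $0$ as $y\to x$. So for any continuous test function bounded by $1$, the defect of $\nu^r$ has limit superior at most $L^{2\varepsilon}-1$ in absolute value.

By (L), a subsequential limit as $r\to0$ obeys the same bound. A further subsequential limit as $\varepsilon\to0$ is invariant. ∎

## 6. When Lebesgue measure is a blow-up

### H-measures under $C^1$ maps

Fix a nonprincipal ultrafilter $\mathcal U$. Let $\mathcal H$ be the separated completion of the space of weakly null sequences in $L^2(\mathbb R^d)$, with inner product $\lim_{\mathcal U}\langle v_n,v_n'\rangle$.

Let $\mathbb P$ be the space of hyperplanes in $\mathbb R^d$. For $a\in C(\mathbb P)$, let $a(D)$ be the Fourier multiplier with symbol $\xi\mapsto a(\xi^\perp)$. Tartar's commutation lemma [Ta] says that $[\phi,a(D)]$ is compact on $L^2$ for every $\phi\in C_0(\mathbb R^d)$. Compact operators vanish on $\mathcal H$. So $\phi\otimes a\mapsto\phi\,a(D)$ defines a representation $\Theta$ of $C_0(\mathbb R^d\times\mathbb P)$ on $\mathcal H$. The spectral measure $\sigma_v$ of a vector $v$ is its *H-measure*.

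For a $C^1$ diffeomorphism $f$, put $U_fv=(v\circ f^{-1})\,|\det D(f^{-1})|^{1/2}$ and $\hat f(x,V)=(f(x),Df(x)V)$.

**Lemma 6.1.** *If the $v_n$ are supported in a fixed compact subset of the domain of $f$, then $\sigma_{U_fv}=\hat f_*\sigma_v$.*

*Proof.* Shrinking the domain, assume that $f:\Omega\to\Omega'$, that both sets are bounded, and that $Df$ and its inverse are bounded. Let $\mathcal H_\Omega$ be the closure of the sequences supported in a compact subset of $\Omega$. It is invariant under $\Theta$, and bounded continuous functions on $\Omega\times\mathbb P$ act on it.

Let $\mathcal G_\Omega\subset\mathcal H_\Omega\otimes\mathbb C^d$ be the closure of the set of sequences $(\nabla w_n)$, where $w_n\to0$ weakly in $H^1$ with supports in a compact subset of $\Omega$. Put $\Pi(\xi)=\xi\xi^t/|\xi|^2$. We claim that $\Pi(D)$ is the orthogonal projection of $\mathcal H_\Omega\otimes\mathbb C^d$ onto $\mathcal G_\Omega$.

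It certainly fixes gradients. Conversely, let $(V_n)$ be weakly null vector fields, and let $\chi\in C_c^\infty(\Omega)$ equal $1$ on their supports. Write $\Pi(D)V_n=\nabla w_n$, where $w_n$ has mean zero on a ball containing $\Omega$. By the theorems of Poincaré and Rellich, $w_n\to0$ in $L^2$ of that ball. Hence
$$\nabla(\chi w_n)=\chi\Pi(D)V_n+o(1)=\Pi(D)V_n+o(1).$$
This proves the claim.

The unitary $U_f:\mathcal H_\Omega\to\mathcal H_{\Omega'}$ intertwines multiplication by $\phi\circ f$ with multiplication by $\phi$. The chain rule gives
$$U_f^{-1}\mathcal G_{\Omega'}=|\det Df|^{1/2}\,Df^{-t}\,\mathcal G_\Omega .$$
By matrix calculus in the commutative algebra, the orthogonal projection onto the right side is $\Theta\big(\Pi(Df(x)^{-t}\xi)\big)$. Since $(Df^{-t}\xi)^\perp=Df(\xi^\perp)$, we obtain
$$U_f^{-1}\Theta(\Pi_{ij})U_f=\Theta(\Pi_{ij}\circ\hat f).$$
The entries $\Pi_{ij}$ generate $C(\mathbb P)$, so the lemma follows. ∎

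### Constructing the field

**Lemma 6.2.** *Suppose $\mu$ is singular to Lebesgue measure and $b=\int P_x(\{\mathrm{Leb}\})\,d\mu>0$. Then there is a nonzero invariant field of finite measures on $\mathbb P$.*

*Proof.* **Step 1: the flat sets.** Put $E(r,\delta)=\{x:\varrho(\mu_{x,r},\mathrm{Leb})<\delta\}$. By the portmanteau theorem there are $r_n\to0$ with $\mu(E(r_n,1/n))\ge b/2$.

Pass to a subsequence so that $b_k=\lim_n\mu(E(r_n,1/k))$ exists for all $k$. Then $b_k$ decreases to some $b'>0$. Choose $\delta_n\to0$ so slowly that $E_n=E(r_n,\delta_n)$ satisfies $\mu(E_n)\to b'$. These sets are asymptotically maximal:
$$\mu\big(E(r_n,\delta_n')\setminus E_n\big)\to0\qquad\text{whenever }\delta_n'\to0. \tag{6.1}$$

Let $E_n^R$ be the $Rr_n$-neighbourhood of $E_n$. The affine group acts continuously on $\mathcal M$ and fixes $\mathrm{Leb}$. So for fixed $R$,
$$\sup_{y\in E_n^R}\varrho(\mu_{y,r_n},\mathrm{Leb})\to0,\qquad \mu(E_n^R\setminus E_n)\to0. \tag{6.2}$$

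Now take a piece. By Lemma 2.1(b), there are $\delta'_n\to0$ such that the following holds for $x\in K$ outside a set of measure $o(1)$: if one of $x,f(x)$ lies in $E_n$, then the other lies in $E(r_n,\delta_n')$. By (6.1) and $f_*(\mu|_K)\ll\mu$,
$$1_{E_n}\circ f-1_{E_n}\to0\quad\text{in measure on }K. \tag{6.3}$$

**Step 2: smoothing does not depend on the kernel.** For $\kappa\in L^1(\mathbb R^d)$ put $\kappa_r=r^{-d}\kappa(\cdot/r)$. For $\phi\in L^1(\mu)$ put
$$T_n(\phi,\kappa)=(1_{E_n}\phi\mu)*\kappa_{r_n}.$$
Its $L^1$ norm is at most $\|\phi\|_1\|\kappa\|_1$. We claim that
$$\textstyle\int\kappa=0\quad\Longrightarrow\quad\|T_n(\phi,\kappa)\|_1\to0. \tag{6.4}$$

By density, assume that $\phi$ is continuous with compact support and that $\kappa\in C_c(B(0,R))$. Then $T_n(\phi,\kappa)-\phi T_n(1,\kappa)\to0$ in $L^1$, so we may take $\phi=1$.

The function $T_n(1,\kappa)$ vanishes outside $E_n^R$. On $E_n^R$ it differs from $\mu*\kappa_{r_n}$ by at most $\|\kappa\|_1\,\mu(E_n^{2R}\setminus E_n)$ in $L^1$. By (6.2) this error tends to $0$, and $|\mu*\kappa_{r_n}|\le o(1)\,r_n^{-d}Z_{r_n}$ uniformly on $E_n^R$. Since $\int r^{-d}Z_r(y)\,dy=\int\omega<\infty$, the claim follows.

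**Step 3: smoothing is equivariant.** Fix a probability density $\kappa\in C_c(\mathbb R^d)$, and write $T_n\phi=T_n(\phi,\kappa)$. Given a piece, write $f_*(\mu|_K)=\rho\mu$. Letting $f_*$ act on densities, we claim that
$$\|f_*(T_n1_K)-T_n\rho\|_1\to0. \tag{6.5}$$

Because $f$ is $C^1$, the density $f_*(\kappa_r(\cdot-x))$ differs from $(Df(x)_*\kappa)_r(\cdot-f(x))$ by $o(1)$ in $L^1$, uniformly for $x\in K$.

Given $\varepsilon>0$, partition $K$ into finitely many Borel sets $K_j$ on which $Df(x)_*\kappa$ is within $\varepsilon$ in $L^1$ of a fixed probability density $\kappa^j$. Write $f_*(\mu|_{K_j})=\rho_j\mu$. By (6.3),
$$\Big\|f_*(T_n1_K)-\sum_jT_n(\rho_j,\kappa^j)\Big\|_1\le\varepsilon+o(1).$$
By (6.4), each $\kappa^j$ may be replaced by $\kappa$. This proves (6.5).

**Step 4: square roots.** For $0\le\phi\in L^1(\mu)$, put $v_n^\phi=\sqrt{T_n\phi}$. This sequence is bounded in $L^2$. It tends to $0$ Lebesgue-a.e., because $\phi\mu$ is singular. So it is weakly null. Let $\sigma_\phi$ be its H-measure.

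The first marginal of $\sigma_1$ is $\lim_{\mathcal U}1_{E_n}\mu$, which is at most $\mu$ and has mass $b'$. Therefore $\sigma_1=\int\delta_x\otimes\nu_x\,d\mu$ for a nonzero field $\nu$ of finite measures.

We use the inequality $\|\sqrt u-\sqrt{u'}\|_2^2\le\|u-u'\|_1$. For continuous $\phi$ it gives $v^\phi=\sqrt\phi\,v^1$ in $\mathcal H$, so $\sigma_\phi=\phi\sigma_1$. By approximation, the last identity holds for all $0\le\phi\in L^1(\mu)$.

The same inequality and (6.5) give $U_fv^{1_K}=v^\rho$ in $\mathcal H$. Lemma 6.1 now yields $\hat f_*(1_K\sigma_1)=\rho\sigma_1$. This says that $Df(x)_*\nu_x=\nu_{f(x)}$ a.e. on $K$. ∎

### Proof of Theorem C

Let $\mu$ be nonatomic and singular. If the points that are not irreducible have positive measure, apply Lemma 4.1. Otherwise, Lemma 4.2 shows that Lemma 5.1 or Lemma 6.2 applies. In every case we obtain a nonzero invariant field of finite measures on $\operatorname{Gr}$. Normalizing it gives an invariant field of probability measures on an invariant set of positive measure.

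Take a maximal disjoint family of invariant sets of positive measure that carry such fields. It is countable, and the complement of its union is invariant. If that complement had positive measure, we could apply the argument to the restriction of $\mu$ to it, contradicting maximality. ∎

## 7. Measures on the torus

**Proof of Theorem B.** (a) We first find a $\Gamma$-equivariant field of probability measures $\nu_x$ on the projective line $\mathbb P^1$. For the nonatomic part of $\mu$, this is Theorem C.

Let $x$ be an atom and suppose $gx=x$. Since $x$ is not a torsion point, $\det(g-1)=0$, so $g$ is unipotent. A group of unipotent matrices fixes a line. Transporting such a line along the orbit of $x$ defines $\nu$ there.

The action of a discrete subgroup of $SL_2(\mathbb R)$ on $\mathbb P^1$ is topologically amenable [BO, Theorem 5.4.1]. So there are continuous maps $\eta^n:\mathbb P^1\to\operatorname{Prob}(\Gamma)$ with $\sup_\ell\|\eta^n_{g\ell}-g\eta^n_\ell\|_1\to0$ for each $g$. Put $\zeta_x^n=\int\eta^n_\ell\,d\nu_x(\ell)$.

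(b) Replace $\mu$ by a positive convex combination of all its translates. This measure is quasi-invariant and still singular. The atoms form a countable invariant set, on which the relation is hyperfinite. On the rest, apply (a) and the Connes–Feldman–Weiss theorem [CFW]: an amenable nonsingular countable equivalence relation is hyperfinite off a null set. ∎

A relation $E$ is *measure reducible* to $F$ if, for every Borel probability measure on its domain, its restriction to some conull Borel set is Borel reducible to $F$. Let $E_0$ be eventual equality of binary sequences. We use two standard facts, recalled in [CM]:

- A countable Borel equivalence relation is hyperfinite exactly when it Borel reduces to $E_0$.
- $E_0$ Borel reduces to every nonsmooth Borel equivalence relation.

**Corollary 7.1.** *Let $E$ be the orbit relation of $SL_2(\mathbb Z)$ on $\mathbb T^2$. Then $E$ is not measure reducible to $E_0$. If a countable Borel equivalence relation $F$ is measure reducible to $E$, then either $F$ is measure reducible to $E_0$, or $E$ is measure reducible to $F$.*

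*Proof.* The group is nonamenable, preserves Haar measure and acts essentially freely. This gives the first statement.

Let $\lambda$ witness that $F$ is not measure reducible to $E_0$. Let $\theta$ be a Borel reduction of $F$ to $E$ on a $\lambda$-conull set. By Theorem B, $\theta_*\lambda$ is not singular. By ergodicity, the saturation $W$ of the image of $\theta$ is Haar-conull. By the Lusin–Novikov theorem, $W$ is Borel and $E|_W$ Borel reduces to $F$.

It remains to measure reduce $E$ to $E|_W$. Let $\mu$ be any probability measure on $\mathbb T^2$. Since $E|_W$ is nonsmooth, the hyperfinite relation $E_0\times{=_{\mathbb R}}$ reduces to it. So $W$ contains uncountably many disjoint invariant Borel sets on which $E$ is nonsmooth. One of them, $N$, is $\mu$-null. Use the identity on $W\setminus N$. By Theorem B, $\mu$-almost all of $\mathbb T^2\setminus W$ can be reduced into $N$. ∎

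## 8. Property FD

**Proof of Theorem A.** Call a unitary representation *approximable* if it is weakly contained in the family of representations with finite image. This class is closed under direct sums, weak containment, restriction, and induction from subgroups of finite index. Hence FD passes to subgroups and to overgroups of finite index.

It therefore suffices to treat $G=\mathbb Z^2\rtimes\Gamma$, where $\Gamma$ is free and of finite index in $SL_2(\mathbb Z)$. We use the theorem of Lubotzky and Shalom [LS] that finitely generated free groups have FD.

A representation of $G$ on a separable space $H$ is a covariant pair $(\pi,u)$ for $\Gamma\curvearrowright\mathbb T^2$. (The dual action is conjugate to the standard one.) Its spectral measure $\mu$ is quasi-invariant, and $\pi$ extends covariantly to bounded Borel functions. Cutting by invariant Borel sets reduces us to three cases.

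*Case 1: $\mu$ is carried by torsion points.* The representation is a direct sum of representations induced from groups $\mathbb Z^2\rtimes\Gamma_x$ with $x$ torsion. The inducing representations have the form $(v,g)\mapsto x(v)\sigma(g)$. The character $x$ has finite image, and the stabilizer $\Gamma_x$ is free and of finite index. So the representation is approximable.

*Case 2: $\mu$ is absolutely continuous.* By ergodicity, $\mu$ is equivalent to Haar measure and the multiplicity is constant. Thus $H=L^2(\mathbb T^2;\mathcal K)$, and each free generator $s$ acts by
$$(u_s\xi)(x)=c_s(x)\,\xi(s^{-1}x)$$
for a measurable map $c_s:\mathbb T^2\to U(\mathcal K)$.

Since $\Gamma$ is free, any choice of the $c_s$ defines a covariant pair. Approximate each $c_s$ in measure, for the strong topology, by unitary-valued functions that are constant on the squares of a grid. The resulting representations converge strongly. So we may assume that the $c_s$ are such step functions.

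The same formula now defines a covariant pair on $\ell^2(X_N;\mathcal K)$, where $X_N=N^{-1}\mathbb Z^2/\mathbb Z^2$ has normalized counting measure. This pair is approximable by Case 1. For $\phi\in C(\mathbb T^2)$, $g\in\Gamma$ and a step function $\xi$, the function
$$x\mapsto\phi(x)\langle(u_g\xi)(x),\xi(x)\rangle$$
is Riemann integrable. Its averages over $X_N$ therefore converge to its integral. Step functions are dense in $H$, so $(\pi,u)$ is approximable.

*Case 3: $\mu$ is singular and gives no mass to torsion points.* Take $\zeta^n$ from Theorem B(a). Define isometries $V_n:H\to H\otimes\ell^2(\Gamma)$ by
$$V_n\xi=\sum_{h\in\Gamma}\pi\big(\zeta^n_\bullet(h)^{1/2}\big)\xi\otimes\delta_h .$$
They intertwine $\pi$ with $\pi\otimes1$. Moreover, $V_n^*(u_g\otimes\lambda_g)V_n=\pi(\theta_{n,g})u_g$, where $\lambda$ is the regular representation of $\Gamma$ and
$$\theta_{n,g}(x)=\sum_h\zeta^n_x(gh)^{1/2}\,\zeta^n_{g^{-1}x}(h)^{1/2}.$$
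These functions tend to $1$ boundedly a.e. So $(\pi,u)$ is weakly contained in $(\pi\otimes1,u\otimes\lambda)$.

The latter is induced from the amenable subgroup $\mathbb Z^2$, so it is weakly contained in the regular representation of $G$. The regular representation falls under Case 2. ∎

We next show that the general question of [SS] has a negative answer.

**Proposition 8.1.** *There is an action of $F_2$ on a compact metrizable space $X$, with dense periodic points, such that the full crossed product $C(X)\rtimes F_2$ is not RFD.*

*Proof.* Realize $\Gamma=F_2$ with finite index in $SL_2(\mathbb Z)$. By Selberg's theorem, there are normal congruence subgroups $N_n$ with two properties. The simple random walks on $\Gamma/N_n$ have second eigenvalue at most some $\theta\in(0,1)$. The length $\ell_n$ of a shortest nontrivial element of $N_n$ tends to infinity.

Let $B_n$ be the ball of radius $\lfloor\ell_n/4\rfloor$. Discarding finitely many $n$, we may assume that $B_n$ injects into $\Gamma/N_n$ and fills at most half of it.

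Let $\hat\Gamma$ be the profinite completion, and let $\Gamma$ act on $(\hat\Gamma\sqcup\{*\})^\Gamma$ by $(gx)(h)=x(hg)$. Define $x_n$ to equal $b$ on $bN_n$ for each $b\in B_n$, and $*$ elsewhere. Its orbit is a copy of $\Gamma/N_n$. Let $X$ be the closure of the union of these orbits.

Any other point $x\in X$ is a limit of translates of $x_n$ with $n\to\infty$. So it satisfies $x(h')x(h)^{-1}=h'h^{-1}$ whenever neither value is $*$. Hence the only other periodic point is the constant $*$.

Let $e$ be the indicator of the clopen set $\{x:x(1)\ne*\}$. Let $A$ be the average of the four unitaries of the generators and their inverses. The space $X$ contains the configurations $h\mapsto hk$ for $k\in\hat\Gamma$. Haar measure on them is invariant, so $\|eAe\|=1$.

A finite-dimensional representation is carried by periodic points. For $\xi=e\xi$, let $a(x)$ be the norm of the component of $\xi$ at $x$. The function $a$ is supported on at most half of each orbit $\Gamma/N_n$. Therefore
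$$|\langle A\xi,\xi\rangle|\le\langle Aa,a\rangle\le\tfrac{1+\theta}2\|\xi\|^2 .$$
So finite-dimensional representations do not recover the norm of $eAe$. ∎

## 9. Stationary measures

**Proof of Theorem D(a).** Let $\mu$ be stationary. Since $p$ is finitely supported, $f_*\mu\ll\mu$ for every $f$ in the support of any $p^{*n}$.

Transport $\mu$ to $\mathbb R^d$ as in Section 2, using a finite partition and bi-Lipschitz charts. This also identifies the tangent spaces with $\mathbb R^d$. Sections 2 and 3 apply to arbitrary measures. Below, $C$ denotes constants depending only on $M$ and the charts.

Let $f_n$ be the composition of the first $n$ steps of the walk, and let $x\sim\mu$ be independent of it. Let $Q_n\in\mathcal X$ be the class of $Df_n(x)^tDf_n(x)$. By the chain rule and stationarity,
$$\mathbb E\log\frac{d(f_n)_*\mu}{d\mu}(f_nx)=nh,$$
where $h\ge0$ is the $p$-average of the relative entropies of $f_*\mu$ with respect to $\mu$. It suffices to prove that $h\le0$.

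*Step 1: $nh\le C-\mathbb EF_x(Q_n)$.* Put $\hat Z_r^\mu(x)=\int(1+\operatorname{dist}(x,y)^2/r^2)^{-d}d\mu(y)$, using Riemannian distance. The estimates (2.1) and (2.2) hold for $\hat Z$, by the same covering argument and by comparison in charts. With $f=f_n$, stationarity gives
$$\mathbb E\log\frac{\hat Z_r^{f_*\mu}(fx)}{\hat Z_r^{\mu}(fx)}=\mathbb E\log\frac{\hat Z_r^{f_*\mu}(fx)}{\hat Z_r^{\mu}(x)}. \tag{9.1}$$

By (2.2), the ratio on the left converges a.e. to the Radon–Nikodym derivative. By (2.1), its reciprocal has bounded expectation, so the negative parts of the logarithms are uniformly integrable. Thus the left side has limit inferior at least $nh$ as $r\to0$.

For fixed $n$, the integrand on the right is bounded, since $f$ is bi-Lipschitz. By (2.2), up to a relative error $o(1)$ we may restrict its integrals to points $y$ near $x$ that lie in the same cell of the partition. For those points,
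$$\operatorname{dist}(x,y)\asymp|y-x|,\qquad\operatorname{dist}(fx,fy)\asymp|Df(x)(y-x)|,$$
with constants independent of $f$. So the integrand is at most $c(Df(x),\mu_{x,r})+C+o(1)$.

Average (9.1) over the measures $\tau_k$ and let $k\to\infty$. Using (3.3), we obtain
$$nh\le C+\mathbb E\int c(Df_n(x),m)\,dP_x(m)=C+\mathbb E\big[I_{f_nx}(1)-I_x(Df_n^tDf_n)\big].$$
The term $I_{f_nx}(1)$ is bounded, by Lemma 3.2. Volume preservation gives $|\det Df_n|\asymp1$ in the charts, so $I_x(Df_n^tDf_n)=F_x(Q_n)+O(1)$. This proves Step 1.

*Step 2: $\lim F_x(Q_n)/n\ge0$ almost surely.* By the geometric form of Oseledets' theorem [Ka], almost surely $\operatorname{dist}(Q_n,\gamma(\ell n))=o(n)$ for some geodesic ray $\gamma$ and some $\ell\ge0$. So the limit exists. It is nonnegative if $\ell=0$ or if $F_x$ has a minimum.

Fix $x$ such that $F_x$ has no minimum. Let $\xi\in\partial\mathcal X$ be an accumulation point of the trajectory $\Phi_t^xo$ from Lemma 4.1. This point does not depend on the walk. Its Busemann function has the form
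$$b_\xi(Q)=\sum_kc_k\log\det(Q|_{V_k})\qquad(\det Q=1),$$
for a flag of subspaces $V_k\in\operatorname{Gr}$ and constants $c_k>0$ [BH, II.10].

Uniform expansion and the strong law for bounded martingale differences give $\liminf\frac1n\log\operatorname{Jac}(Df_n|_{V_k})>0$ almost surely. Hence
$$\liminf_n b_\xi(Q_n)/n>0\quad\text{almost surely}. \tag{9.2}$$

Suppose that $\lim F_x(Q_n)/n<0$, and let $\eta$ be the endpoint of $\gamma$. Being convex and Lipschitz, $F_x$ is nonincreasing along every ray to $\eta$. Thus $\langle\nabla F_x,\nabla b_\eta\rangle\ge0$, and the trajectory $\Phi^x_to$ stays in the horoball $\{b_\eta\le b_\eta(o)\}$. By convexity, so does the ray from $o$ to $\xi$.

The asymptotic slope of $b_\eta$ towards $\xi$ equals that of $b_\xi$ towards $\eta$, because any two boundary points lie in the boundary of a common flat. So $\lim b_\xi(Q_n)/n\le0$. By (9.2), this happens with probability zero, which proves Step 2.

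The quantities $F_x(Q_n)/n$ are uniformly bounded. Steps 1 and 2 therefore give $h\le0$. ∎

**Proof of Theorem D(b).** Let $\mu$ be ergodic and stationary. By (a), it is invariant. By ergodicity it is atomic, absolutely continuous, or nonatomic and singular. In the first case it is uniform on a finite orbit. In the second case its density is invariant, and so is constant where it is positive.

In the third case, Theorem C gives an invariant probability measure $\int\delta_x\otimes\nu_x\,d\mu$ on $\operatorname{Gr}(TM)$. Let $\hat\mu$ be a nonzero restriction of it to the planes of one dimension. Then
$$\chi(f)=\int\log\operatorname{Jac}(Df|_V)\,d\hat\mu(V)$$
is a homomorphism on the group generated by the support of $p$. Uniform expansion of $p$ gives $\int\chi\,dp>0$. Uniform expansion of $\check p$ gives $\int\chi\,dp<0$. This is a contradiction. ∎

## References

[AB] S. Adams, W. Ballmann, *Amenable isometry groups of Hadamard spaces*, Math. Ann. 312 (1998).

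[Be] B. Bekka, *On the full C\*-algebras of arithmetic groups and the congruence subgroup problem*, Forum Math. 11 (1999).

[BEFR1] A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, *Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method*, arXiv:2502.14042.

[BEFR2] A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, *Absolute continuity of invariant measures for random diffeomorphisms*, arXiv:2610.22654.

[BFLM] J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, *Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus*, J. Amer. Math. Soc. 24 (2011).

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BO] N. Brown, N. Ozawa, *C\*-Algebras and Finite-Dimensional Approximations*, Amer. Math. Soc., 2008.

[BQ] Y. Benoist, J.-F. Quint, *Mesures stationnaires et fermés invariants des espaces homogènes*, Ann. of Math. 174 (2011).

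[BRH] A. Brown, F. Rodriguez Hertz, *Measure rigidity for random dynamics on surfaces and related skew products*, J. Amer. Math. Soc. 30 (2017).

[BZ] T. Bénard, Z. Zhang, *Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime*, arXiv:2605.27008.

[CFW] A. Connes, J. Feldman, B. Weiss, *An amenable equivalence relation is generated by a single transformation*, Ergodic Theory Dynam. Systems 1 (1981).

[CM] C. Conley, B. Miller, *Measure reducibility of countable Borel equivalence relations*, Ann. of Math. 185 (2017).

[FW] F. Fournier-Facio, R. Willett, *The Local Lifting Property, Property FD, and stability of approximate representations*, arXiv:2603.18456.

[Gé] P. Gérard, *Microlocal defect measures*, Comm. Partial Differential Equations 16 (1991).

[GSV] D. Guo, S. Shamai, S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005).

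[Ho] M. Hochman, *Dynamics on fractals and fractal distributions*, arXiv:1008.3731.

[HR] M. Hochman, A. Rapaport, *Hausdorff dimension of planar self-affine sets and measures with overlaps*, J. Eur. Math. Soc. 24 (2022).

[Ka] V. Kaimanovich, *Lyapunov exponents, symmetric spaces, and a multiplicative ergodic theorem for semisimple Lie groups*, J. Soviet Math. 47 (1989).

[LS] A. Lubotzky, Y. Shalom, *Finite representations in the unitary dual and Ramanujan groups*, Contemp. Math. 347 (2004).

[Pa] S. J. Patterson, *The limit set of a Fuchsian group*, Acta Math. 136 (1976).

[PP] M. Payaró, D. Palomar, *Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels*, IEEE Trans. Inform. Theory 55 (2009).

[Sh] T. Shulman, *The MF property for amalgamated free products*, arXiv:2603.13564.

[SS] T. Shulman, A. Skalski, *RFD property for groupoid C\*-algebras of amenable groupoids and for crossed products by amenable actions*, arXiv preprint, May 2023.

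[Ta] L. Tartar, *H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations*, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
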